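\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[hmargin=32mm,vmargin=36mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{tw}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{wtw}{Theorem}
\renewcommand{\thewtw}{\Alph{wtw}}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{de}[lem]{Definition}
\newtheorem{ex}[lem]{Example}

\newcommand{\wid}{\operatorname{wd}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Limit sets and the Tits alternative]{Limit sets and the Tits alternative for systolic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

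\begin{abstract}
Let $G$ be a group with a bound on the orders of its finite subgroups, acting properly on a uniformly locally finite systolic complex. We show that an element of $G$ acts trivially on the limit set of $G$ if and only if it is virtually central. This was known for hyperbolic elements of cocompact groups. For cocompact groups we show that fixing a non-empty open subset of the boundary pointwise is already enough. The main step is the Tits alternative: $G$ either contains a non-abelian free group or is virtually abelian of rank at most $2$. In particular, the Tits alternative holds for all systolic groups. We also deduce that $G$ is $C^*$--simple exactly when it acts faithfully on its limit set.
\end{abstract}

\maketitle

\section{Introduction}

Systolic complexes are the simply connected flag simplicial complexes without induced cycles of length $4$ or $5$. They were introduced in \cite{Che, JS06, Hag} as a combinatorial model of nonpositive curvature, and the groups that act on them geometrically are called \emph{systolic groups}. This class contains the finitely presented $C(6)$ small cancellation groups (see \cite{OsaPry}), the uniform lattices in products of two trees that preserve the factors \cite{EP}, and groups of arbitrarily large virtual cohomological dimension \cite{JS06}. All complexes in this article are assumed to be uniformly locally finite.

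Osajda and Przytycki \cite{OP09} compactified a systolic complex $X$ by a boundary $\partial X$, on which the automorphisms of $X$ act. It is natural to ask how much of a group is lost in passing to this action. Prytu\l a \cite[Theorem~A]{PryA} proved that if $G$ acts geometrically on $X$ and $h\in G$ is hyperbolic, then $h$ acts trivially on $\partial X$ exactly when it is \emph{virtually central}, that is, when its centraliser $C_G(h)$ has finite index in $G$. The model for this result is a theorem of Ruane on $\mathrm{CAT}(0)$ groups \cite{Rua}.

We remove both the assumption that the action is cocompact and the assumption that the element is hyperbolic. The role of the boundary is then played by the \emph{limit set} $\Lambda G\subset \partial X$, which consists of the accumulation points of an orbit. We say that $G$ has \emph{bounded torsion} if the orders of its finite subgroups are bounded. Systolic groups have this property \cite[Corollary~1.3]{Prz}, so our results apply to all of their subgroups.

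\begin{wtw}[Theorems~\ref{tw:kernel} and \ref{tw:open}]\label{tw:A}
Let $G$ be a group with bounded torsion acting properly on a systolic complex $X$, and let $g$ be any element of $G$.
\begin{enumerate}
\item The element $g$ acts trivially on $\Lambda G$ if and only if $C_G(g)$ has finite index in $G$.
\item If the action is cocompact, then $\Lambda G=\partial X$, and $C_G(g)$ has finite index as soon as $g$ fixes a non-empty open subset of $\partial X$ pointwise.
\end{enumerate}
\end{wtw}

Part (1) fails without the bound on torsion (Example~\ref{ex:torsion}). Part (2) says that, modulo its kernel, the action of a systolic group on the boundary is topologically free. For results of this kind on $\mathrm{CAT}(0)$ spaces, based on rank one isometries, see \cite{MWY}. We do not know whether the second assertion of (2) holds for limit sets of actions that are not cocompact.

The argument in \cite{PryA} depends on the fact that the rays issuing from a vertex pass close to every point of $X$, and that the centraliser acts cocompactly on the set of vertices of bounded displacement. Both facts come from cocompactness. To prove (1) we instead determine the algebraic structure of the kernel of the action on $\Lambda G$, by means of the following theorem.

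\begin{wtw}[Theorems~\ref{tw:free} and \ref{tw:amenable}]\label{tw:B}
Let $G$ be a group with bounded torsion acting properly on a systolic complex $X$. Then one of the following holds:
\begin{enumerate}
\item $G$ is virtually $\ZZ^k$ for some $k\le 2$,
\item $G$ contains a free subgroup $F$ of rank $2$, whose orbit maps are quasi-isometric embeddings, and which acts non-trivially on $\Lambda F$.
\end{enumerate}
In particular, every systolic group satisfies the Tits alternative and has no infinite torsion subgroups.
\end{wtw}

Theorem~\ref{tw:B} answers the two questions in \cite[Remark~3.4]{PryB}, which ask, under the same hypotheses, whether amenable subgroups are virtually abelian and whether the Tits alternative holds. Elementary amenable subgroups were treated in \cite{PryB}. The alternative was known for $2$--dimensional systolic complexes by work of Osajda and Przytycki \cite{OP21}, who do not need local finiteness. Torsion subgroups were known to be finite in $C(6)$ groups \cite{Dud}, and the same was recently proved for $\mathrm{CAT}(0)$ groups \cite{HIJKW}.

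For non-amenable $G$ we take the generators of $F$ from a random walk. The idea of producing free subgroups at random goes back to Guivarc'h \cite{Gui}, and the drift of random walks is also central to \cite{HIJKW}. Positive drift supplies paths which are locally almost geodesic. This alone is not enough, since in a flat such a path can turn slowly and close up. Our key tool is the \emph{width} of the interval between two vertices. We show that a path cannot turn if the intervals along it are all wide, nor if they are all thin, and that the random walk always provides one of these two situations.

For amenable $G$ we follow the averaging strategy of Adams and Ballmann \cite{AB}. The metric on $X$ is convex only up to an additive error, and it has no strict convexity. We compensate for this by using the asphericity of full subcomplexes of $X$.

Together with a criterion from \cite{BKKO}, the two theorems show that the action on the limit set detects simplicity of the reduced $C^*$--algebra.

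\begin{wtw}[Theorem~\ref{tw:cstar}]\label{tw:C}
Let $G$ be a group with bounded torsion acting properly on a systolic complex. Then the following are equivalent:
\begin{enumerate}
\item $G$ acts faithfully on $\Lambda G$,
\item every non-trivial conjugacy class of $G$ is infinite,
\item $G$ is $C^*$--simple.
\end{enumerate}
\end{wtw}

\subsubsection*{Organisation}
Section~\ref{sec:prelim} collects the results that we quote. Sections~\ref{sec:free} and \ref{sec:amenable}, which are independent of each other, prove Theorem~\ref{tw:B} for non-amenable and for amenable groups respectively. Theorems~\ref{tw:A} and \ref{tw:C} are proved in Section~\ref{sec:kernel}.

\section{Systolic complexes and limit sets}\label{sec:prelim}

Here we fix the notation and state the known facts on which the proofs rest.

\subsection{Systolic complexes}
Throughout, $X$ is a systolic complex with a bound on the degrees of its vertices, and $O\in X$ is a base vertex. Distances and geodesics are taken in the $1$--skeleton. The ball $B_r(x)$ is the full subcomplex spanned by the vertices at distance at most $r$ from $x$. A subcomplex is \emph{convex} if it contains all geodesics between its vertices. Groups act by simplicial automorphisms, and an action is \emph{proper} if vertex stabilisers are finite.

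\begin{prop}\label{prop:basic}
The following hold in $X$.
\begin{enumerate}
\item Balls are convex and contractible \cite[Corollary~7.5]{JS06}, \cite[Section~2]{OP09}.
\item Let $p$ and $v$ be vertices. The neighbours of $v$ that are closer to $p$ than $v$ are pairwise adjacent. Any two adjacent vertices at the same distance from $p$ have a common neighbour that is closer to $p$ \cite[Lemma~7.7]{JS06}.
\item Full subcomplexes are aspherical \cite[Lemma~4.4]{JS07}.
\end{enumerate}
\end{prop}

\begin{tw}\label{tw:known}
Let $G$ be a group with bounded torsion acting properly on $X$.
\begin{enumerate}
\item Every element of infinite order has a positive power that translates along a bi-infinite geodesic \cite[Theorem~3.5]{Els}.
\item Every elementary amenable subgroup is virtually $\ZZ^k$ with $k\le2$ \cite[Proposition~2.3]{PryB}.
\item Every subgroup isomorphic to $\ZZ^2$ has finite index in its normaliser \cite[Lemma~2.1]{PryB}.
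\end{enumerate}
\end{tw}

\subsection{Boundaries and limit sets}\label{subsec:boundary}
The boundary is built in \cite{OP09} from the class of \emph{good geodesics}; see also \cite[Sections~2 and 5]{PryA}. Any two vertices are joined by a good geodesic, and the class is closed under automorphisms, reversal and passing to subgeodesics. A geodesic ray is good if its finite subgeodesics are. We regard geodesics as maps defined on real intervals, by setting $\gamma(t)=\gamma(\lfloor t\rfloor)$.

By \cite[Corollary~3.4]{OP09} there is a constant $D_0$ such that good geodesics $\gamma,\eta$ of lengths $n,m$ with a common origin satisfy $d(\gamma(cn),\eta(cm))\le c\,d(\gamma(n),\eta(m))+D_0$ for $c\in[0,1]$. It follows that there is a positive integer $D$ such that for all good geodesics or rays $\gamma,\eta$, all parameters $s_0,s_1,t_0,t_1$ and all $c\in[0,1]$ we have
\begin{equation}\label{eq:convex}
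d(\gamma(s_c),\eta(t_c))\le(1-c)\,d(\gamma(s_0),\eta(t_0))+c\,d(\gamma(s_1),\eta(t_1))+D,
\end{equation}
where $s_c=(1-c)s_0+cs_1$ and $t_c=(1-c)t_0+ct_1$. To see this, compare both $\gamma$ and $\eta$ with a good geodesic from $\gamma(s_0)$ to $\eta(t_1)$, and absorb the rounding errors in $D$.

Two good rays are \emph{equivalent} if they stay at bounded distance, and $\partial X$ is the set of equivalence classes $[\xi]$. Letting $s_1=t_1\to\infty$ in \eqref{eq:convex}, we see that equivalent rays satisfy
\begin{equation}\label{eq:monotone}
d(\xi(t'),\eta(t'))\le d(\xi(t),\eta(t))+D\qquad\text{for } t\le t'.
\end{equation}
Let $\cR$ be the set of good rays issuing from $O$. It is compact in the topology of pointwise convergence, and it meets every equivalence class \cite[Corollary~3.10]{OP09}.

The space $X\cup\partial X$ is compact and metrisable. We use two features of its topology, both from \cite[Section~4]{OP09}.
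\begin{enumerate}
\item[(T1)] If good geodesics from $O$ to $x_n$ converge pointwise to $\xi\in\cR$, then $x_n\to[\xi]$.
\item[(T2)] Let $U\subset\partial X$ be open, and let $\eta\in\cR$ with $[\eta]\in U$. For every $R$ there is $n$ such that $[\xi]\in U$ whenever $\xi\in\cR$ and $d(\xi(n),\eta(n))\le R$.
\end{enumerate}

A \emph{limit ray} of a sequence of vertices $(x_n)$ is a ray in $\cR$ which is the pointwise limit, along a subsequence, of good geodesics from $O$ to $x_n$. Every unbounded sequence has one. By (T1), the limit set $\Lambda G$ consists of the classes of limit rays of sequences in the orbit $GO$. We record two immediate consequences of \eqref{eq:convex}. If $\xi$ is a limit ray of $(x_n)$ and $g$ is an automorphism, then $g\xi$ is equivalent to a limit ray of $(gx_n)$. If $G$ acts cocompactly, then $\Lambda G=\partial X$.

\section{Free subgroups}\label{sec:free}

In this section we prove the non-amenable half of Theorem~\ref{tw:B}. It needs no assumption on torsion.

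\begin{tw}\label{tw:free}
Let $G$ be a non-amenable group acting properly on $X$. Then $G$ contains a free subgroup $F$ of rank $2$, whose orbit maps are quasi-isometric embeddings, and which acts non-trivially on $\Lambda F$.
\end{tw}

We first study intervals, then prove a local-to-global principle for two kinds of paths, and finally find such paths in an orbit of $G$.

\subsection{Intervals and their width}
For vertices $x,y,z$ define the \emph{excess} and the \emph{interval} by
\[e(x,z,y)=d(x,z)+d(z,y)-d(x,y),\qquad I(x,y)=\{z\mid e(x,z,y)=0\}.\]
A \emph{layer} of $I(x,y)$ is the set of its vertices at a given distance from $x$. Being the vertex set of an intersection of two balls, a layer is convex.

\begin{de}
The \emph{width} $\wid(x,y)=\wid(y,x)$ is the largest diameter of a layer of $I(x,y)$.
\end{de}

The first three parts of the next lemma are familiar consequences of weak modularity (cf.\ \cite{Che}). We include the short proofs.

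\begin{lem}\label{lem:intervals}
Let $x,y,p,z,z'$ be vertices of $X$.
\begin{enumerate}
\item There is a geodesic $(v_0,\dots,v_n)$ from $x$ to $y$ along which the increments $d(p,v_{i+1})-d(p,v_i)$ are non-decreasing. We call it \emph{$p$--adapted}.
\item If $z\notin I(x,y)$, then $z$ has a neighbour $t$ with $d(t,y)<d(z,y)$ and $d(x,t)\le d(x,z)$.
\item We have $d(z,I(x,y))\le e(x,z,y)$.
\item We have $d(z,z')\le\wid(x,y)+|d(x,z)-d(x,z')|+2e(x,z,y)+2e(x,z',y)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose the geodesic so that $\sum_i d(p,v_i)$ is minimal. Suppose that the increment drops at $v_i$, and put $k=d(p,v_i)$. Up to reversing the geodesic, $d(p,v_{i-1})=k-1$ and $d(p,v_{i+1})\in\{k-1,k\}$. We apply Proposition~\ref{prop:basic}(2). The value $k-1$ is impossible, as $v_{i-1}$ and $v_{i+1}$ are not adjacent. Hence $v_i$ and $v_{i+1}$ have a common neighbour $v$ with $d(p,v)=k-1$. It is different from $v_{i-1}$, and so adjacent to it. Replacing $v_i$ by $v$ decreases the sum, a contradiction.

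(2) Let $t$ be the second vertex of an $x$--adapted geodesic from $z$ to $y$. If the first increment were $1$, then all of them would be, and $z$ would lie in $I(x,y)$.

(3) The vertex $t$ in (2) has smaller excess than $z$, so this follows by induction.

(4) Put $e=e(x,z,y)$ and $e'=e(x,z',y)$. By (3) there are $\hat z,\hat z'\in I(x,y)$ with $d(z,\hat z)\le e$ and $d(z',\hat z')\le e'$. Moving $\hat z$ along a geodesic from $x$ to $y$ by at most $|d(x,z)-d(x,z')|+e+e'$, we reach the layer of $\hat z'$. Adding up the distances gives the claim.
\end{proof}

The following lemma is the heart of the argument. Its point is that $e(p,x,y)$ does not appear in the conclusion, so that errors do not accumulate across a wide interval.

\begin{lem}\label{lem:wide}
If $\wid(x,y)\ge 10\big(e(p,x,y)+e(x,y,q)\big)+2$, then $e(p,y,q)\le e(x,y,q)$.
\end{lem}

\begin{proof}
It suffices to find a vertex $v\in I(x,y)\cap I(p,q)$. Indeed, we then have
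\[d(p,q)+d(x,y)=\big(d(p,v)+d(v,y)\big)+\big(d(x,v)+d(v,q)\big)\ge d(p,y)+d(x,q),\]
which is the required inequality.

\textbf{Case 1: $e(p,x,y)=e(x,y,q)=0$.} Every $s\in I(x,y)$ then lies in $I(x,q)$ and satisfies
\[d(p,s)=d(p,x)+d(x,s),\qquad d(s,q)=d(s,y)+d(y,q).\]
Since layers are convex and $\wid(x,y)\ge2$, some layer contains a geodesic $(z,v,z')$. Put $i=d(x,v)$ and $k=d(p,v)=d(p,z)=d(p,z')$. Suppose that $v\notin I(p,q)$. By Lemma~\ref{lem:intervals}(2), the vertex $v$ has a neighbour $t$ which is closer to $q$ and satisfies $d(p,t)\le k$. As $v\in I(x,q)$, we have $d(x,t)=i+1$.

We now use Proposition~\ref{prop:basic}(2) three times. Let $c$ be a common neighbour of $z$ and $v$ that is closer to $y$. Then $c\in I(x,y)$, so $d(p,c)=k+1$. The vertices $c$ and $t$ are thus distinct neighbours of $v$ that are closer to $q$, and hence they are adjacent. Next, $t$ and $z$ are distinct neighbours of $c$ that are closer to $p$, and hence they are adjacent too. By symmetry $t$ is adjacent to $z'$. So $(z,t,z')$ is a geodesic that leaves the convex ball $B_i(x)$, a contradiction.

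\textbf{Case 2: the general case.} Put $r=e(p,x,y)+e(x,y,q)$. On a $p$--adapted geodesic from $x$ to $y$, at most $e(p,x,y)$ increments differ from $1$, and they come first. So there is $x'\in I(x,y)$ with $d(x,x')\le e(p,x,y)$ and $e(p,x',y)=0$. In the same way there is $y'\in I(x',y)$ with $d(y,y')\le e(x',y,q)\le e(x,y,q)$ and $e(x',y',q)=0$. Note that $e(p,x',y')=0$ and $I(x',y')\subset I(x,y)$.

If $z,z'$ lie in one layer of $I(x,y)$, then each of the numbers $|d(x',z)-d(x',z')|$, $e(x',z,y')$ and $e(x',z',y')$ is at most $2r$. Lemma~\ref{lem:intervals}(4) gives $\wid(x,y)\le\wid(x',y')+10r$. Thus $\wid(x',y')\ge2$, and Case 1 provides a vertex of $I(x',y')\cap I(p,q)$.
\end{proof}

\subsection{Wide and thin chains}

\begin{de}
Let $r\ge1$ and let $L\ge100r$ be an integer. An \emph{$(L,r)$--chain} is a sequence of vertices $x_0,\dots,x_N$ such that
\[|d(x_{j-1},x_j)-L|\le r\qquad\text{and}\qquad e(x_{j-1},x_j,x_{j+1})\le r\]
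whenever these are defined. It is \emph{wide} if $\wid(x_{j-1},x_j)\ge22r$ for all $j$, and it is \emph{thin} if $\wid(x_{j-1},x_{j+1})\le r$ for all $j$.
\end{de}

These conditions are unchanged when the sequence is reversed.

\begin{prop}\label{prop:chains}
Let $x_0,\dots,x_N$ be an $(L,r)$--chain which is wide or thin.
\begin{enumerate}
\item For $0\le j<N$ we have $d(x_0,x_{j+1})\ge d(x_0,x_j)+L-7r$.
\item Let $0<j<N$. If $z\in I(x_j,x_0)$ and $z'\in I(x_j,x_N)$ are both at distance $L$ from $x_j$, then $d(z,z')>r$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1) it is enough to show that $e(x_0,x_j,x_{j+1})\le6r$. This is trivial for $j=0$.

\textbf{Case 1: the chain is wide.} Lemma~\ref{lem:wide}, applied to $(p,x,y,q)=(x_0,x_{j-1},x_j,x_{j+1})$, shows by induction that $e(x_0,x_j,x_{j+1})\le r$. This proves (1). Reversing the chain we get $e(x_{j-1},x_j,x_N)\le r$. One more application of the lemma, to $(x_0,x_{j-1},x_j,x_N)$, gives $e(x_0,x_j,x_N)\le r$. Hence
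\[d(z,z')\ge d(x_0,x_N)-d(x_0,z)-d(z',x_N)\ge 2L-r>r.\]

\textbf{Case 2: the chain is thin.} We prove (1) by induction on $j$. Let $j\ge1$, and note that $d(x_{j-1},x_{j+1})\ge2L-3r$. On an $x_0$--adapted geodesic from $x_{j-1}$ to $x_{j+1}$, take the vertex $v$ with $d(x_{j-1},v)=d(x_{j-1},x_j)$. By Lemma~\ref{lem:intervals}(4) we have $d(v,x_j)\le3r$. The inductive hypothesis now gives $d(x_0,v)>d(x_0,x_{j-1})$. So some increment before $v$ equals $1$, and therefore all increments after $v$ do. Thus $e(x_0,v,x_{j+1})=0$, and $e(x_0,x_j,x_{j+1})\le6r$.

For (2), observe that by (1) both $z$ and $x_{j-1}$ lie in the ball of radius $d(x_0,x_j)-L+7r$ around $x_0$. By convexity so does $I(z,x_{j-1})$. Lemma~\ref{lem:intervals}(3) yields
\[L-7r\le d(x_j,I(z,x_{j-1}))\le e(z,x_j,x_{j-1})\le 2L+r-d(z,x_{j-1}).\]
Hence $d(z,x_{j-1})\le L+8r$, and by symmetry $d(z',x_{j+1})\le L+8r$. Suppose that $d(z,z')\le r$. Then $d(z,x_{j+1})\le L+9r$, so that $e(x_{j-1},z,x_{j+1})\le20r$ and $d(x_{j-1},z)\ge L-12r$. Applying Lemma~\ref{lem:intervals}(4) to the interval $I(x_{j-1},x_{j+1})$, we obtain
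\[L=d(z,x_j)\le r+13r+40r+2r=56r,\]
a contradiction.
\end{proof}

\subsection{Random generators}

\begin{proof}[Proof of Theorem~\ref{tw:free}]
Passing to a subgroup, we may assume that $G$ is finitely generated. Let $(Z_n)$ be the simple random walk on $G$ for a finite symmetric generating set. By Kingman's subadditive ergodic theorem, $d(O,Z_nO)/n$ converges almost surely to a constant $\ell$. By Kesten's criterion there is $\kappa<1$ with $\mathbb P(Z_n=g)\le\kappa^n$ for all $g$ and $n$. Since the action is proper and the degrees in $X$ are bounded, the number of $g\in G$ with $d(O,gO)\le R$ grows at most exponentially in $R$. Hence $\mathbb P(d(O,Z_nO)\le cn)\to0$ for small $c>0$, and so $\ell>0$.

Put $W_n=\wid(O,Z_nO)$. One of the following holds.
\begin{enumerate}
\item[(a)] We have $W_n/n\to0$ in probability. In this case put $\varepsilon=\ell/200$.
\item[(b)] There is $\delta>0$ such that $\mathbb P(W_n\ge\delta n)\ge\delta$ for infinitely many $n$. In this case put $\varepsilon=\min\{\ell/200,\delta/22\}$.
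\end{enumerate}
Let $L=\lfloor\ell n\rfloor$ and $r=\varepsilon n$, with $n$ so large that $L\ge100r$ and $r\ge D$. Let $g_1,\dots,g_4$ be independent copies of $Z_n$. Call the $g_i^{\pm1}$ \emph{letters}, and call a pair of letters $(s,s')$ \emph{admissible} if their indices differ. The walk is symmetric, so for an admissible pair the product $ss'$ has the law of $Z_{2n}$. Therefore, with probability tending to $1$ as $n\to\infty$, all letters and all admissible pairs satisfy
\begin{equation}\label{eq:letters}
|d(O,sO)-L|\le r/4,\qquad d(O,ss'O)\ge2L-r/2.
\end{equation}
In case (a), with probability tending to $1$ we also have $\wid(O,ss'O)\le r$ for all admissible pairs. In case (b), for infinitely many $n$, with probability at least $\delta^4$ we have $\wid(O,sO)\ge22r$ for all letters; note that $\wid(O,s^{-1}O)=\wid(O,sO)$. In either case we can fix $n$ and $g_1,\dots,g_4$ for which both \eqref{eq:letters} and the condition on widths hold.

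Put $a=g_1g_2$ and $b=g_3g_4$. A reduced word in $a,b$ expands to a word $s_1\cdots s_N$ in which all pairs of consecutive letters are admissible. By our choices, the vertices $x_j=s_1\cdots s_jO$ form an $(L,r)$--chain, which is thin in case (a) and wide in case (b). Proposition~\ref{prop:chains}(1) gives $d(O,x_N)\ge N(L-7r)$. So $a$ and $b$ freely generate a subgroup $F$ whose orbit maps are quasi-isometric embeddings.

Let $\xi$ be a limit ray of $(a^kO)_k$. Then $b\xi$ is equivalent to a limit ray $\xi'$ of $(ba^kO)_k$. For $k,k'\ge1$ the word $a^{-k}ba^{k'}$ is reduced. Translating its chain by $a^k$, we get a wide or thin chain from $a^kO$ to $ba^{k'}O$ that passes through $O$. Proposition~\ref{prop:chains}(2) gives $d(\xi(L),\xi'(L))>r\ge D$. By \eqref{eq:monotone} the rays $\xi$ and $\xi'$ are not equivalent, so $b$ moves the point $[\xi]\in\Lambda F$.
\end{proof}

\section{Amenable subgroups}\label{sec:amenable}

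The aim of this section is the other half of Theorem~\ref{tw:B}.

\begin{tw}\label{tw:amenable}
Let $A$ be an amenable group with bounded torsion acting properly on $X$. Then $A$ is virtually $\ZZ^k$ for some $k\le2$.
\end{tw}

\subsubsection*{Outline of the proof}
Write $A',A'',A'''$ for the successive derived subgroups of $A$. We define an analogue $\cT$ of the unit ball in the Tits cone of a $\mathrm{CAT}(0)$ space, and show that it is at most $2$--dimensional. This gives a fixed point theorem in $\cT$. Averaging convex functions, we then find a point of $\partial X$ fixed by $A''$. Finally, we show that a one-ended subgroup of $A'''$, moved along a ray towards that point, would sweep out something $3$--dimensional. Both dimension bounds come from the lemma of the next subsection.

\subsection{Boundaries of cubes}

\begin{lem}\label{lem:cube}
Let $\varphi\colon\partial[0,1]^3\to X$ be continuous. Let $V_i^-$ and $V_i^+$ be the vertex sets of the smallest subcomplexes containing the images of the faces $\{s_i=0\}$ and $\{s_i=1\}$. Then $d(V_i^-,V_i^+)\le2$ for some $i\in\{1,2,3\}$.
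\end{lem}

\begin{proof}
Suppose not, and let $Y$ be the full subcomplex spanned by the six sets $V_i^\pm$. Define $f_i(y)=d(y,V_i^-)-d(y,V_i^+)$ on the vertices of $Y$, and extend affinely over simplices. Then $\pm f_i>0$ on every simplex that has a vertex in $V_i^\pm$. So $f=(f_1,f_2,f_3)$ has no zero on $Y$. By Proposition~\ref{prop:basic}(3), the map $\varphi$ extends to $\bar\varphi\colon[0,1]^3\to Y$. The function $f_i\circ\bar\varphi$ is negative on $\{s_i=0\}$ and positive on $\{s_i=1\}$. By the Poincar\'e--Miranda theorem $f\circ\bar\varphi$ has a zero, a contradiction.
\end{proof}

We will obtain $\varphi$ by \emph{filling in a grid}. Suppose that a surface is tiled by squares, and that its vertices are mapped to vertices of $X$ so that the ends of each edge go to vertices at distance at most $J$. Map the edges to geodesics. By Proposition~\ref{prop:basic}(1), the map extends over each square inside the ball of radius $2J$ around the image of one of its corners.

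\subsection{The Tits ball}

\begin{de}
A real function $u$ on the vertices of $X$ is \emph{coarsely convex} if it is $1$--Lipschitz and, in the notation of \eqref{eq:convex}, every good geodesic $\gamma$ satisfies
\[u(\gamma(s_c))\le(1-c)\,u(\gamma(s_0))+c\,u(\gamma(s_1))+D.\]
\end{de}

By \eqref{eq:convex}, the distance from a vertex is coarsely convex. The class is closed under automorphisms, adding constants, averages and pointwise limits.

For $v=(\xi,\lambda)\in\cR\times[0,1]$ write $v(t)=\xi(\lambda t)$. We identify $\xi$ with $(\xi,1)$. For such $v,w$ and for a coarsely convex $u$, each of the functions $\psi(t)=d(v(t),w(t))$ and $\psi(t)=u(v(t))-u(O)$ satisfies $(\psi(t)-D)/t\le\psi(T)/T$ for $0<t\le T$. Therefore the limits
\[\rho(v,w)=\lim_{t\to\infty}\frac{d(v(t),w(t))}{t},\qquad u_\infty(v)=\lim_{t\to\infty}\frac{u(v(t))}{t}\]
exist, and for all $t\ge0$ we have
\begin{equation}\label{eq:slope}
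d(v(t),w(t))\le t\rho(v,w)+D,\qquad u(v(t))\le u(O)+t\,u_\infty(v)+D.
\end{equation}
If $v_n\to v$ in the compact space $\cR\times[0,1]$, then for fixed $t$ we eventually have $d(v_n(t),v(t))\le1$. So \eqref{eq:slope} shows that $\rho(\cdot,w)$ and $u_\infty$ are lower semicontinuous on $\cR\times[0,1]$.

\begin{de}
The \emph{Tits ball} $(\cT,\rho)$ is the metric space obtained from $\cR\times[0,1]$ by identifying points at $\rho$--distance zero. A subset of $\cT$ is \emph{weakly closed} if its preimage in $\cR\times[0,1]$ is closed. All other topological terms in $\cT$ refer to $\rho$.
\end{de}

The functions $u_\infty$ are $1$--Lipschitz on $\cT$. The pairs with $\lambda=0$ give a single point $0\in\cT$. An automorphism $g$ acts isometrically on $\cT$ by $g(\xi,\lambda)=(\xi',\lambda)$, where $\xi'\in\cR$ is equivalent to $g\xi$. By \eqref{eq:slope}, if $g$ fixes $(\xi,\lambda)$ and $\lambda>0$, then $g$ fixes $[\xi]\in\partial X$.

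\begin{lem}\label{lem:bicombing}
There are maps $m_s\colon\cT\times\cT\to\cT$, for $s\in[0,1]$, which are equivariant under all automorphisms of $X$ and satisfy:
\begin{enumerate}
\item $m_0(v,w)=v$, $m_s(v,v)=v$, and $\rho(m_s(v,w),m_{s'}(v,w))\le2|s-s'|$,
\item $\rho(m_s(v,w),m_s(v',w'))\le(1-s)\rho(v,v')+s\rho(w,w')$,
\item $u_\infty(m_s(v,w))\le(1-s)u_\infty(v)+s\,u_\infty(w)$ for every coarsely convex $u$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. Let $(x_n)$ be a sequence of vertices, put $l_n=d(O,x_n)$, and suppose that $\lambda=\lim_\omega l_n/n\le1$. Choose good geodesics $\gamma_n$ from $O$ to $x_n$. If $\lambda>0$, let $\xi\in\cR$ be their pointwise $\omega$--limit and put $\Lim x_n=(\xi,\lambda)$. Otherwise put $\Lim x_n=0$. In both cases, for fixed $t$ the vertex $(\Lim x_n)(t)$ is within distance $1$ of $\gamma_n(tl_n/n)$ for $\omega$--almost all $n$. Use \eqref{eq:convex} and coarse convexity with $c=t/n$, take the $\omega$--limit, divide by $t$, and let $t\to\infty$. For every automorphism $g$ and every second sequence $(y_n)$ as above, this gives
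\begin{equation}\label{eq:Lim}
\rho(g\Lim x_n,\Lim y_n)\le\lim_\omega\frac{d(gx_n,y_n)}{n},\qquad u_\infty(\Lim x_n)\le\lim_\omega\frac{u(x_n)}{n}.
\end{equation}
In particular $\Lim x_n\in\cT$ does not depend on the choice of the $\gamma_n$, and $\Lim v(n)=v$.

Given $v$ and $w$, let $\zeta_n$ be a good geodesic from $v(n)$ to $w(n)$, of length $k_n\le2n$. Its vertices are within $n+D$ of $O$, so we may put $m_s(v,w)=\Lim\zeta_n(sk_n)$. By \eqref{eq:convex} and \eqref{eq:Lim} we have
\[\rho(g\,m_s(v,w),m_s(v',w'))\le(1-s)\rho(gv,v')+s\rho(gw,w').\]
This shows that $m_s$ is well defined and equivariant, and it proves (2). Properties (1) and (3) follow directly from \eqref{eq:Lim}.
\end{proof}

Call $Q\subset\cT$ \emph{convex} if $m_s(Q\times Q)\subset Q$ for all $s$. Closed $\rho$--balls and the sets $\{u_\infty\le c\}$ are convex and weakly closed. An \emph{essential $k$--cube} is a continuous map $[0,1]^k\to\cT$ under which opposite faces have disjoint images.

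\begin{lem}\label{lem:dimension}
There is no essential $3$--cube in $\cT$.
\end{lem}

\begin{proof}
Suppose that $\Phi$ is one, and represent each point $\Phi(x)$ by an element of $\cR\times[0,1]$. Choose $\varepsilon>0$ such that the images of opposite faces are more than $3\varepsilon$ apart, and choose a finite $\varepsilon$--net in the image of each face. For all large $t$, net points $v,w$ of opposite faces satisfy $d(v(t),w(t))\ge3\varepsilon t$. By \eqref{eq:slope}, any $x,y$ in opposite faces then satisfy $d(\Phi(x)(t),\Phi(y)(t))\ge\varepsilon t-2D$. Put $J=D+1$ and fix such a $t$ with $\varepsilon t-2D>4J+2$.

Take a square grid on $\partial[0,1]^3$ so fine that $\rho(\Phi(x),\Phi(y))\le1/t$ for adjacent grid vertices. By \eqref{eq:slope}, the map $x\mapsto\Phi(x)(t)$ sends these to vertices at distance at most $J$. Filling in the grid, we contradict Lemma~\ref{lem:cube}.
\end{proof}

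\begin{lem}\label{lem:compact}
Let $Q\subset\cT$ be non-empty and convex. Then there are a compact set $Z\subset Q$ and $\delta\in(0,1)$ such that for every $v\in Q$ there is $z\in Z$ with $m_\delta(z,v)\in Z$.
\end{lem}

\begin{proof}
A point is an essential $0$--cube. Let $\Phi$ be an essential $k$--cube in $Q$ with $k\in\{0,1,2\}$ as large as possible, and let $Z$ be its image. Choose $\delta$ so that the images of opposite faces are more than $4\delta$ apart. For $v\in Q$ consider the $(k+1)$--cube $(x,s)\mapsto m_{\delta s}(\Phi(x),v)$ in $Q$. By Lemma~\ref{lem:bicombing}(1), its first $k$ pairs of opposite faces have disjoint images. It is not essential, by the choice of $k$ or by Lemma~\ref{lem:dimension}. So the images of the faces $s=0$ and $s=1$ meet.
\end{proof}

\subsection{Fixed points on the boundary}
The next proof is the normal structure argument of Brodskii and Milman \cite{BM}.

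\begin{lem}\label{lem:fixed}
If a group of automorphisms of $X$ preserves a non-empty, weakly closed, convex set $Q\subset\cT$, then it fixes a point of $Q$.
\end{lem}

\begin{proof}
By compactness of $\cR\times[0,1]$ and Zorn's lemma, we may assume that $Q$ is minimal among such invariant sets. Suppose that its diameter $\Delta$ is positive. Take $Z$ and $\delta$ from Lemma~\ref{lem:compact}, and let $z_1,\dots,z_k$ be a $(\delta\Delta/2)$--net in $Z$. For $v\in Q$ and $z\in Z$, Lemma~\ref{lem:bicombing} gives $\rho(m_\delta(z,v),v)\le(1-\delta)\Delta$. So every $v\in Q$ is within $(1-\delta/2)\Delta$ of some $z_j$.

Put $y_1=z_1$ and $y_j=m_{1/j}(y_{j-1},z_j)$. For every $v\in Q$ we get
\[\rho(y_k,v)\le\frac1k\sum_{j=1}^k\rho(z_j,v)\le\Big(1-\frac{\delta}{2k}\Big)\Delta=:\Delta'.\]
Hence the set $\{y\in Q\mid\rho(y,v)\le\Delta'\text{ for all }v\in Q\}$ is non-empty. It is invariant, weakly closed and convex, and its diameter is at most $\Delta'<\Delta$. This contradicts minimality.
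\end{proof}

\begin{prop}\label{prop:AB}
Let $A$ be an amenable group acting on $X$, such that $A'$ has unbounded orbits. Then there are a ray $\xi\in\cR$ and a coarsely convex function $f$ such that $A''$ fixes $[\xi]$, the function $f$ is $A'''$--invariant, and $f_\infty(\xi)<0$.
\end{prop}

\begin{proof}
Let $M\subset\cR$ consist of the rays $\eta$ such that $f_\infty(\eta)\le0$ for every $A'$--invariant coarsely convex function $f$. This set is closed, by lower semicontinuity. Its image in $\cT$ is $A$--invariant, because $A'$ is normal. It is non-empty, since such an $f$ is at most $f(O)+D$ along any limit ray of a sequence in $A'O$.

Let $\cH$ be the set of coarsely convex functions $u$ such that $u(O)=0$ and $u_\infty(\eta)=-1$ for some $\eta\in M$. It contains the function $\lim_n(d(\cdot,\eta(n))-n)$ for each $\eta\in M$. By \eqref{eq:slope}, the condition $u_\infty(\eta)=-1$ means that $u(\eta(n))\le D-n$ for all $n$. As $M$ is compact, $\cH$ is therefore compact in the topology of pointwise convergence. The group $A$ acts on $\cH$ by the homeomorphisms $(a\cdot u)(x)=u(a^{-1}x)-u(a^{-1}O)$, and we have $(a\cdot u)_\infty(av)=u_\infty(v)$. By amenability there is an $A$--invariant probability measure $\nu$ on $\cH$.

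For a Borel set $B\subset\cH$ of positive measure, put $f^B=\nu(B)^{-1}\int_Bu\,d\nu(u)$. This function is coarsely convex, and $f^B_\infty=\nu(B)^{-1}\int_Bu_\infty\,d\nu(u)$ by dominated convergence. If a subgroup $H\subset A$ preserves $B$ up to null sets, then
\[f^B(ax)=f^B(x)+f^B(aO)\qquad\text{for }a\in H.\]
It follows that $f^B_\infty$ is $H$--invariant. Moreover, $a\mapsto f^B(aO)$ is a homomorphism $H\to\mathbb R$, so $f^B$ is $H'$--invariant.

\begin{claim}
There are $v_0\in\cT$ and a set $B$ of positive measure, $A''$--invariant up to null sets, such that $f^B_\infty(v_0)<0$.
\end{claim}

The Claim implies the proposition. Indeed, by Lemma~\ref{lem:fixed} the group $A''$ fixes a point $(\xi,\lambda)$ of the set $\{v\mid f^B_\infty(v)\le f^B_\infty(v_0)\}$. Then $\lambda f^B_\infty(\xi)<0$, so $\lambda>0$, and we can take $f=f^B$.

To prove the Claim we may assume that $f^{\cH}_\infty\ge0$ on $\cT$, as otherwise $B=\cH$ works. Then $Q=\{v\mid f^{\cH}_\infty(v)=0\}$ is convex and $A$--invariant, and it contains $0$. It also contains $M$, since $f^{\cH}$ is $A'$--invariant. Define $\Psi\colon Q\to L^2(\cH,\nu)$ by $\Psi(v)(u)=u_\infty(v)$. For $v,w\in Q$, both sides of the inequality in Lemma~\ref{lem:bicombing}(3) have integral zero. So equality holds for almost every $u$, that is,
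\[\Psi(m_s(v,w))=(1-s)\Psi(v)+s\Psi(w).\]
Let $W$ be the real linear span of $\Psi(Q)$. It is invariant under the orthogonal representation of $A$ on $L^2(\cH,\nu)$.

We show first that $\dim W\le2$. Suppose that $\Psi(v_1),\Psi(v_2),\Psi(v_3)$ are linearly independent. For $s_1,s_2,s_3\in[0,\frac12]$, the map $\Psi$ takes $m_{s_3}(m_{s_2}(m_{s_1}(0,v_1),v_2),v_3)$ to
\[(1-s_3)(1-s_2)s_1\Psi(v_1)+(1-s_3)s_2\Psi(v_2)+s_3\Psi(v_3).\]
This vector determines $(s_1,s_2,s_3)$. We have thus embedded a $3$--cube in $\cT$, contrary to Lemma~\ref{lem:dimension}.

Next we show that $W\neq0$. Take $Z\subset Q$ and $\delta$ from Lemma~\ref{lem:compact}. If $W=0$, then for almost every $u$ the function $u_\infty$ vanishes on a countable dense subset of $Z$, and hence on $Z$. Pick such a $u$, and $\eta\in M$ with $u_\infty(\eta)=-1$. There is $z\in Z$ with $m_\delta(z,\eta)\in Z$. But $u_\infty(m_\delta(z,\eta))\le-\delta$, a contradiction.

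The orthogonal groups $O(1)$ and $O(2)$ are metabelian, so $A''$ acts trivially on $W$. Choose $v_0\in Q$ with $\Psi(v_0)\ne0$. This function is $A''$--invariant and has integral zero. Hence the set $B$ on which it is negative is as in the Claim.
\end{proof}

\subsection{Stabilisers of boundary points}
The following lemma adapts the obstruction to embedding products in systolic complexes from \cite{JS07}, which was applied to minimal displacement sets in \cite{OsaPry}. Case (2) will be needed in Section~\ref{sec:kernel}.

\begin{lem}\label{lem:stabiliser}
Let $H$ be a finitely generated group with bounded torsion, which acts properly on $X$ and fixes $[\xi]$, where $\xi\in\cR$. Suppose that either
\begin{enumerate}
\item there is an $H$--invariant coarsely convex function $f$ with $f_\infty(\xi)<0$, or
\item the centre of $H$ is finite.
\end{enumerate}
Then $H$ is not one-ended.
\end{lem}

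\begin{proof}
Fix a finite generating set $S$, with word length $|\cdot|$. Choose $J\ge1$ with $d(\xi(t),s\xi(t))\le J$ for all $s\in S$ and $t\ge0$. For $R\ge0$ put
\begin{align*}
P_R&=\{h\in H\mid d(h\xi(t),\xi(t))\le R\text{ for some }t\},\\
P_R^*&=\{h\in H\mid d(h\xi(t),\xi(t'))\le R\text{ for some }t,t'\}.
\end{align*}
By \eqref{eq:monotone}, any finitely many elements of $P_R$ move a common vertex $\xi(t)$ by at most $R+D$. The sizes of balls of this radius and the orders of vertex stabilisers are uniformly bounded, so $P_R$ is finite.

We show that $P_R^*$ is finite as well. Let $d(h\xi(t),\xi(t'))\le R$. In case (1) we have $|f(\xi(t))-f(\xi(t'))|\le R$. Letting $s_1\to\infty$ in the definition of coarse convexity gives $f(\xi(t_2))\le f(\xi(t_1))+(t_2-t_1)f_\infty(\xi)+D$ for $t_1\le t_2$. So $|t-t'|\le R'$, where $R'=(R+D)/|f_\infty(\xi)|$, and $h\in P_{R+R'}$. In case (2), note that $d(sh\xi(t),h\xi(t))\le2R+J$ for $s\in S$, and hence $h^{-1}Sh\subset P_{2R+J}$. So the elements of $P_R^*$ induce only finitely many inner automorphisms, and they lie in finitely many cosets of the centre.

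Choose a positive integer $r$ such that $|h|<2r$ for all $h\in P^*_{4J+2}$, and suppose that $H$ is one-ended. Let $\beta$ be a bi-infinite geodesic in the Cayley graph with $\beta(0)=1$. There is a path from $\beta(3r)$ to $\beta(-3r)$ through elements of length at least $3r$. This path and the restrictions of $\beta$ to $[-3r,-r]$, $[-r,r]$ and $[r,3r]$ form a quadrilateral whose opposite sides are at distance at least $2r$. Repeating vertices if necessary, parametrise it by a map $\alpha$ from the integer points of $\partial[0,n]^2$ to $H$ that takes sides to sides.

Put $K=J\max_x|\alpha(x)|$ and $T=2K+3$. On the integer points of $\partial[0,n]^2\times[0,T]$ define $\varphi(x,t)=\alpha(x)\xi(t)$. Adjacent points go to vertices at distance at most $J$. By the choice of $r$, points of opposite vertical faces go to vertices at distance more than $4J+2$. Fill in the grid. The bottom and top loops lie in the balls $B_K(\xi(0))$ and $B_K(\xi(T))$, and we extend $\varphi$ over the two horizontal faces inside these balls. The resulting map contradicts Lemma~\ref{lem:cube}.
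\end{proof}

\begin{proof}[Proof of Theorem~\ref{tw:amenable}]
By Theorem~\ref{tw:known}(2) it is enough to show that $A$ is elementary amenable. This is clear if $A'$ is finite. Otherwise $A'$ has unbounded orbits, and Proposition~\ref{prop:AB} applies. By Lemma~\ref{lem:stabiliser}(1), no finitely generated subgroup $H\subset A'''$ is one-ended. Nor does $H$ have infinitely many ends, since by Stallings' theorem it would then contain a non-abelian free group. So $H$ is finite, or it maps onto $\ZZ$ or the infinite dihedral group with finite kernel.

Let $m$ bound the orders of finite subgroups of $A$, and put $k=(2m)!$. Each $H$ as above has a cyclic subgroup of index at most $2m$, and that subgroup contains all $k$--th powers in $H$. Hence the $k$--th powers in $A'''$ commute, and they generate an abelian normal subgroup $P$. The image of each $H$ in $A'''/P$ has order at most $2mk$, so $A'''/P$ is finite. Thus $A'''$ is virtually abelian, and $A$ is elementary amenable.
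\end{proof}

Theorems~\ref{tw:free} and \ref{tw:amenable} together prove Theorem~\ref{tw:B}.

\section{Isometries acting trivially on the limit set}\label{sec:kernel}

We now identify the kernel of the action on the limit set. Afterwards we turn to open sets of fixed points and to $C^*$--simplicity.

\subsection{The kernel of the action}

\begin{tw}\label{tw:kernel}
Let $G$ be a group with bounded torsion acting properly on $X$. An element $g\in G$ acts trivially on $\Lambda G$ if and only if $C_G(g)$ has finite index in $G$.
\end{tw}

We begin with a consequence of Theorem~\ref{tw:amenable}.

\begin{lem}\label{lem:normal}
Let $G$ be as in Theorem~\ref{tw:kernel}, and let $N$ be an infinite amenable normal subgroup. Then $N$ has a finite-index subgroup $A$, isomorphic to $\ZZ$ or $\ZZ^2$, such that $A$ is normal in $G$ and $C_G(A)$ has finite index in $G$.
\end{lem}

\begin{proof}
By Theorem~\ref{tw:amenable}, the group $N$ has a characteristic finite-index subgroup $A\cong\ZZ^k$ with $k\in\{1,2\}$. It is normal in $G$. If $k=1$, then $C_G(A)$ has index at most $2$. If $k=2$, then $A$ itself has finite index, by Theorem~\ref{tw:known}(3).
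\end{proof}

\begin{proof}[Proof of Theorem~\ref{tw:kernel}]
\textbf{The ``if'' direction.} The element $g$ has finitely many conjugates, so there is $K$ with $d(x,gx)\le K$ for all $x\in GO$. By \eqref{eq:convex} we have $d(x,gx)\le K+D$ along good geodesics between points of $GO$, and hence along limit rays. So $g$ fixes $\Lambda G$ pointwise.

\textbf{The ``only if'' direction.} Let $N$ be the kernel of the action of $G$ on $\Lambda G$. Every subgroup $F\subset N$ acts trivially on $\Lambda F\subset\Lambda G$, so $N$ is amenable by Theorem~\ref{tw:free}. If $N$ is finite, then its elements have finitely many conjugates. Otherwise $\Lambda G\neq\emptyset$, and we take $A\subset N$ from Lemma~\ref{lem:normal}.

\begin{claim}
The subgroup $A$ is central in $N$.
\end{claim}

Suppose that $h\in N$ induces a non-trivial automorphism $\theta$ of $A$. It has finite order, and $A$ has rank at most $2$. So either $-1$ is an eigenvalue of $\theta$, or $A\cong\ZZ^2$ and $\theta$ fixes no non-trivial element. In the second case $\langle A,h\rangle$ is a one-ended group with finite centre that fixes a point of $\partial X$. This contradicts Lemma~\ref{lem:stabiliser}(2).

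In the first case there is a non-trivial $a\in A$ with $hah^{-1}=a^{-1}$. By Theorem~\ref{tw:known}(1), after passing to a power we may assume that $a$ translates along a geodesic. Then the excess $e(a^nO,O,a^{-n'}hO)$ is bounded by a constant $K$ for all $n,n'\ge0$. Let $\xi$ be a limit ray of $(a^nO)$. The ray $h\xi$ is equivalent to a limit ray $\xi'$ of $(ha^nO)=(a^{-n}hO)$, and the bound on the excess gives $d(\xi(t),\xi'(t))\ge2t-K$ for $t\in\mathbb N$. So $h$ moves the point $[\xi]\in\Lambda G$, a contradiction. This proves the Claim.

By Schur's theorem, a group whose centre has finite index has finite derived subgroup. As $N$ is finitely generated, its torsion elements therefore form a finite normal subgroup $T$, and $N/T$ is free abelian. Let $g\in N$ and $j=[N:A]$. For $c\in C_G(A)$ we have $(cgc^{-1})^j=g^j$, since $g^j\in A$. Roots in $N/T$ are unique, so $cgc^{-1}\in gT$. As $C_G(A)$ has finite index, $g$ has finitely many conjugates in $G$.
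\end{proof}

\begin{ex}\label{ex:torsion}
The bound on torsion cannot be dropped. Let $G=\big(\bigoplus_{\mathbb N}\ZZ/3\big)\rtimes\langle\iota\rangle$, where the involution $\iota$ acts by inversion. It is the increasing union of the subgroups $G_n=(\ZZ/3)^n\rtimes\langle\iota\rangle$ for $n\ge0$. Joining each coset $gG_n$ to $gG_{n+1}$ gives a one-ended tree $X$ with degrees at most $4$, on which $G$ acts properly. So $\iota$ acts trivially on the single point $\Lambda G=\partial X$, although $C_G(\iota)=\langle\iota\rangle$. Being an infinite torsion group, $G$ also violates the conclusion of Theorem~\ref{tw:B}.
\end{ex}

\subsection{Open sets of fixed points}
Here we use the almost extendability theorem \cite[Theorem~B]{PryA}. It implies that if $X$ is noncompact and admits a geometric action, then there is a constant $E$ such that every vertex lies within distance $E$ of a ray in $\cR$.

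\begin{tw}\label{tw:open}
Let $G$ act geometrically on $X$. If $g\in G$ fixes a non-empty open set $U\subset\partial X$ pointwise, then $C_G(g)$ has finite index in $G$.
\end{tw}

\begin{proof}
Put $K=d(O,gO)+D+2E$. We first show that there are arbitrarily large balls on which $g$ moves every vertex by at most $K$. Take $\eta\in\cR$ with $[\eta]\in U$. Given $k$, let $n$ be as in (T2) for $R=2(k+E)$. For a vertex $x\in B_k(\eta(n))$, choose $\xi\in\cR$ and $t\in\mathbb N$ with $d(x,\xi(t))\le E$. Then $|t-n|\le k+E$, so $d(\xi(n),\eta(n))\le R$ and $[\xi]\in U$. Thus $g\xi$ is equivalent to $\xi$, and \eqref{eq:monotone} gives $d(x,gx)\le K$.

Let $P\subset G$ be the finite set of elements that move $O$ by at most $K$, and let $S$ be a finite symmetric generating set of $G$ containing $1$. By cocompactness, if $k$ is large then the ball above contains $cS^{|P|}O$ for some $c\in G$. Hence for $0\le j\le|P|$ the sets
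\[P_j=\{(ch)^{-1}g(ch)\mid h\in S^j\}\]
lie in $P$. They are non-empty and nested, so $P_j=P_{j+1}$ for some $j<|P|$. The finite set $P_j$ is then invariant under conjugation by $S$, and so it is the whole conjugacy class of $g$.
\end{proof}

\subsection{$C^*$--simplicity}
A discrete group with only countably many amenable subgroups is $C^*$--simple if and only if it has no non-trivial amenable normal subgroup \cite[Theorem~6.11]{BKKO}. We apply this criterion in the way Kar and Sageev do for cube complexes \cite{KS}.

\begin{tw}\label{tw:cstar}
For a group $G$ with bounded torsion acting properly on $X$, the three conditions of Theorem~\ref{tw:C} are equivalent.
\end{tw}

\begin{proof}
Conditions (1) and (2) are equivalent by Theorem~\ref{tw:kernel}. The group $G$ is countable, and its amenable subgroups are finitely generated by Theorem~\ref{tw:amenable}, so the criterion applies. The kernel of the action on $\Lambda G$ is normal, and it is amenable by Theorem~\ref{tw:free}. Hence (3) implies (1). Finally, every non-trivial amenable normal subgroup contains a non-trivial element with finitely many conjugates in $G$. This is clear if the subgroup is finite, and it follows from Lemma~\ref{lem:normal} otherwise. Hence (2) implies (3).
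\end{proof}

\end{document}
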